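\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ab}{\bar\alpha}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[ISOPERIMETRIC REGIONS IN COMPLEX PROJECTIVE SPACE]{STABLE HYPERSURFACES AND ISOPERIMETRIC\\ REGIONS IN COMPLEX PROJECTIVE SPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $\varepsilon>0$ such that, for all large $n$, every isoperimetric region of $\CP^n$ with volume fraction within $\varepsilon$ of $1/2$ is a tube around a linear subspace $\CP^k$. All but a bounded number of the $n$ possible values of $k$ occur, in increasing order. This confirms Berger's conjecture on a range of volumes independent of the dimension.
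\end{abstract}

\maketitle

\section{Introduction}

A boundary of least area for its enclosed volume is a stable hypersurface of constant mean curvature. One can therefore try to solve an isoperimetric problem by classifying such hypersurfaces. This was done in space forms by Barbosa--do Carmo \cite{BC} and Barbosa--do Carmo--Eschenburg \cite{BCE}, in the Gaussian space by McGonagle--Ross \cite{MR}, and recently in the anti-Gaussian space by Bai--Xia \cite{BX} and in $\mathrm{Nil}_3$ by Espinar--Mira \cite{EM}. In each case the minimizers form a single family up to isometry.

In the complex projective space $\CP^n$ there are $n$ competing families. For $0\le k\le n-1$, let $T_k(r)$ be the tube of radius $r\in(0,\pi/2)$ around a linear subspace $\CP^k$. Its complement is a tube around $\CP^{n-1-k}$, and each family has stable members \cite{BCE}. Berger \cite{Berger} conjectured that, as the volume increases, the isoperimetric regions are successively tubes around $\CP^0,\CP^1,\dots,\CP^{n-1}$; see also \cite{Ros} and \cite[Conjecture 4.6]{Viana}. For sufficiently small volumes they are geodesic balls \cite{Nardulli}.

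The real projective space was studied by Ritor\'e--Ros \cite{RR}, do Carmo--Ritor\'e--Ros \cite{CRR} and Viana \cite{Viana}. The problem in $\RP^{2n+1}$ gives a lower bound for the problem in $\CP^n$, but the bound is attained only at volumes where a real minimizer is $S^1$-invariant. We do not use it.

We divide volumes and perimeters by the volume of $\CP^n$. Our main result is the following.

\begin{theorem}\label{thm:main}
There are absolute constants $\varepsilon>0$, $n_0$ and $k_0$ such that, for $n\ge n_0$, every isoperimetric region in $\CP^n$ of volume $V\in[\frac12-\varepsilon,\frac12+\varepsilon]$ is a tube $T_k(r)$. The dimension $k$ is nondecreasing in $V$. For each $k$ with $k_0\le k\le n-1-k_0$, there is an open interval of volumes on which the tubes around $\CP^k$ are the only isoperimetric regions.
\end{theorem}

Thus all but a bounded number of the transitions predicted by Berger take place, whatever the dimension. We do not compute the constants. The conjecture for $n<n_0$, and for volumes outside this range, is not settled here.

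Since $\varepsilon$ is independent of $n$, we can let $n\to\infty$. This gives a case of the $S^1$-invariant version of the symmetric Gaussian problem of Barthe \cite{Barthe} and Heilman \cite{Heilman}. The centrally symmetric version has been solved for volumes near $0$ and $1$ by Barchiesi--Julin \cite{BJ}, and in the plane by Milman \cite{Milman}.

\begin{corollary}\label{cor:gauss}
Let $0<|V-\frac12|<\varepsilon$ and $d\ge(V-\frac12)^{-2}$. Among $S^1$-invariant subsets of $\C^d$ of Gaussian measure $V$, the least Gaussian perimeter is attained by a centered round cylinder $B^{2j}_R\times\C^{d-j}$ or by its complement.
\end{corollary}

Let us outline the proof. Write $H$ for the mean curvature of the boundary and $\alpha=A(J\nu,J\nu)$, and let $\ab$ be the mean of $\alpha$.

The first step is an inequality of Heintze--Karcher type for $H+\ab/3$. It comes from a divergence identity on the level sets of the solution of a nonlinear torsion problem. Applied on both sides of the boundary, it shows that $H/\sqrt n$ and $\ab/\sqrt n$ are small near half volume, and it expresses $H+\ab/3$ in terms of $V$.

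The second step uses stability. On the lift to $S^{2n+1}$ we take the matrix-valued test function
\[
(1+\eta)\nu\nu^*-(1-\eta)xx^*-\tfrac{\ab}2(x\nu^*+\nu x^*)-x\nu^*R,
\]
where the constant matrix $R$ makes the mean zero. For $\eta=0$, functions of this kind appear in \cite{CRR,Viana}. The factors $1\pm\eta$ compensate the error caused by $H\ne0$. The outcome is that either the region is a tube, or $\nu\approx-\frac H2x$ in some fixed direction $e$. In the second case the function $|e^*x|^2$, minus its mean, is destabilizing as soon as
\[
1-\tfrac12\ab H-\tfrac14H^2
\]
is sufficiently positive. The last step obtains this positivity from the first step and the concavity of the isoperimetric profile, by induction outward from $V=\frac12$.

The first step is in the spirit of Ros's use of Reilly's formula \cite{Ros87} and of monotonicity formulas along level sets \cite{AM}. Index one minimal hypersurfaces in projective spaces are studied in \cite{RL}. The half-volume problem in flat tori was recently solved by a two-sided comparison in \cite{LS}.

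Section \ref{sec:prelim} collects the basic identities and compares the tubes with each other. Sections \ref{sec:HK} and \ref{sec:stable} contain the first two steps, and Section \ref{sec:proof} proves Theorem \ref{thm:main} and Corollary \ref{cor:gauss}. The auxiliary Dirichlet problem is solved in Appendix \ref{app}.

\section{Preliminaries for hypersurfaces in complex projective space}\label{sec:prelim}

We give $\CP^n$ holomorphic sectional curvature $4$ and put $m=2n$. The letter $C$ and the symbols $\lesssim$, $O(\cdot)$ refer to absolute constants unless stated otherwise.

Let $\Omega$ be an isoperimetric region of volume $V$ and perimeter $P=I(V)$. Its boundary consists of a smooth hypersurface $\Sigma$ and a closed set of dimension at most $2n-8$ \cite{Morgan}. With $\nu$ the outer normal and $A=\overline\nabla\nu$, the mean curvature $H=\tr A$ is constant. The profile $I$ is strictly concave \cite{Bayle}, $I(V)=I(1-V)$, and
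\begin{equation}\label{eq:concave}
I(V')\le I(V)+H(V'-V)\qquad\text{for all }V'.
\end{equation}
We write $[f]$ for the mean of $f$ over $\Sigma$ and $\|f\|=[|f|^2]^{1/2}$. Put
\[
q=|A|^2+2n+2,\qquad L=\Delta+q,\qquad Q(f)=\bigl[|\nabla f|^2-q|f|^2\bigr].
\]
Stability means that $Q(f)\ge0$ when $[f]=0$. We apply it entrywise to complex vectors and matrices, in the form
\begin{equation}\label{eq:stab}
Q(f)+2\bigl\langle[qf],[f]\bigr\rangle-[q]\,|[f]|^2=Q(f-[f])\ge0 .
\end{equation}
In particular $\Sigma$ is connected and $m\|f-[f]\|^2\le\|\nabla f\|^2$.

The singular set has zero capacity. By the usual cutoff argument \cite{SZ,MoR}, $|A|\in L^2$, stability holds for bounded $W^{1,2}$ functions, and the divergence theorem holds for $L^2$ fields with integrable divergence. This covers all integrations by parts on $\Sigma$ below.

On any oriented hypersurface set $\xi=J\nu$ and
\[
A\xi=\alpha\xi+J\beta,\qquad\beta\perp\xi,\nu .
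\]
Split the compression of $A$ to $\xi^\perp$ as $A_0+S$, where $A_0$ commutes and $S$ anticommutes with $J$. The next lemma is Yano's formula \cite{Yano} applied to $\xi$.

\begin{lemma}\label{lem:kahler}
We have $\dv\xi=0$, $\nabla_\xi\xi=-\beta$, and
\begin{equation}\label{eq:kahler}
q=4n+\alpha H+\mathcal E+\dv\beta,\qquad\mathcal E:=|\beta|^2+2|S|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be the tangential part of $J$. Then $\nabla\xi=\varphi A$, which gives the first two claims. Hence $-\dv\beta=\mathrm{Ric}_\Sigma(\xi,\xi)+\tr(\varphi A)^2$. By the Gauss equation,
\[
\mathrm{Ric}_\Sigma(\xi,\xi)=2n-2+\alpha H-\alpha^2-|\beta|^2 .
\]
Finally, $\tr(\varphi A)^2=|S|^2-|A_0|^2$ and $|A|^2=\alpha^2+2|\beta|^2+|A_0|^2+|S|^2$.
\end{proof}

Lift the hypersurface to an $S^1$-invariant hypersurface of $S^{2n+1}\subset\C^{n+1}$. It has dimension $m$, position vector $x$, normal $\nu$ and shape operator $\hat A$. Here $\hat A(ix)=i\nu=\xi$ and $q=m+|\hat A|^2$. The operator $D=-i\partial_\xi$ satisfies
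\begin{equation}\label{eq:D}
Dx=\nu,\qquad D\nu=x+\alpha\nu+\beta,\qquad D(x\nu^*)=\nu\nu^*-x(D\nu)^* .
\end{equation}
On $\Sigma$ we have $[Df]=0$, and we define
\[
\begin{gathered}
X=[xx^*],\quad Y=[\nu\nu^*],\quad Z=[x\nu^*],\quad W=x\nu^*+\nu x^*,\\
\ab=[\alpha],\qquad G=q-2m,\qquad\zeta=(\alpha-\ab)\nu+\beta .
\end{gathered}
\]
The matrix $Z$ is Hermitian because $[D(xx^*)]=0$. For matrices, $|\cdot|$ is the Hilbert--Schmidt norm.

\begin{lemma}[Basic identities]\label{lem:basic}
On $\Sigma$,
\begin{align}
\Delta(xx^*)&=4-2(m+1)xx^*-2\nu\nu^*-HW,\label{eq:Dxx}\\
L(x\nu^*)=L(\nu x^*)&=-H(xx^*+\nu\nu^*)+2\mathcal A,\label{eq:Lxn}\\
L(\nu\nu^*)&=-G\nu\nu^*-HW+2\mathcal B,\label{eq:Lnn}
\end{align}
where $\mathcal A,\mathcal B$ are Hermitian and
\[
\mathcal Ax=\nu,\qquad\mathcal A\nu=\mathcal Bx=D\nu,\qquad\nu^*\mathcal B\nu=|D\nu|^2 .
\]
Moreover,
\begin{gather}
(m+1)X+HZ+Y=2,\qquad[qx\nu^*]=2mZ+H(Y-X),\label{eq:moments}\\
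B:=Y-X-\ab Z=[x\zeta^*].\label{eq:B}
\end{gather}
\end{lemma}

\begin{proof}
We have $\Delta x=-mx-H\nu$ and $\Delta\nu=-|\hat A|^2\nu-Hx$. For a real orthonormal tangent frame $e_j$ of the lift, $\sum e_je_j^*=2-xx^*-\nu\nu^*$. The product rule gives \eqref{eq:Dxx}--\eqref{eq:Lnn} with
\[
\mathcal A=\sum e_j(\hat Ae_j)^*,\qquad\mathcal B=\sum\hat Ae_j(\hat Ae_j)^* .
\]
Their values on $x,\nu$ follow from $(\hat Ae_j)^*x=-i\langle\xi,e_j\rangle$ and $(\hat Ae_j)^*\nu=-i\langle\hat A\xi,e_j\rangle$. Averaging \eqref{eq:Dxx} and using $[(\Delta x)\nu^*]=[x(\Delta\nu)^*]$ gives \eqref{eq:moments}. Averaging \eqref{eq:D} gives \eqref{eq:B}.
\end{proof}

For an isoperimetric region or a tube, we use the normalized quantities
\[
h=\frac H{\sqrt{4n}},\qquad y=\frac{\ab}{\sqrt{4n}},\qquad z=\rho_*(1-2V),\qquad\delta_0=|z|+\frac1{\sqrt n},
\]
where $\rho_*=\sqrt{\pi/2}$. We also put $P_*=\sqrt{2n/\pi}$.

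\begin{lemma}[Comparison of tubes]\label{lem:tubes}
There is $\varepsilon_1>0$ with the following property. For $\delta_0\le\varepsilon_1/10$, among the tubes of volume $V$ with $|h|+|y|\le\varepsilon_1$, those of least perimeter satisfy
\[
h=\tfrac32z+O(\delta_0^3),\qquad P=P_*(1+O(\delta_0^2)),\qquad|k-k_*(z)|<1 .
\]
Here $k_*$ is continuous and strictly decreasing, $k_*(-z)=n-1-k_*(z)$, and $k_*(z)\le z^{-2}$ for $z>0$. The optimal $k$ is nondecreasing in $V$.
\end{lemma}

\begin{proof}
The area of $\partial T_k(r)$ is proportional to $\sin^pr\cos^{p'}r$, where $p'=2k+1$ and $p+p'=2n$. Also $\alpha=2\cot2r$ and $H=p\cot r-p'\tan r$. With $\mu=1/n$, this gives $dH/dr=-4n-\alpha H$ and
\begin{equation}\label{eq:k}
k=\frac{n-1}2+\frac{ny-h}{2\sqrt{y^2+\mu}} .
\end{equation}
Let $e^{\psi(t)}$ be the ratio of the areas at the radii $r+t/\sqrt{4n}$ and $r$. Then
\[
\psi''=-1-\frac{g'}g\psi',\quad\psi(0)=0,\quad\psi'(0)=h,\qquad g=\cos\sqrt\mu t+y\frac{\sin\sqrt\mu t}{\sqrt\mu},
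\]
on the interval about $0$ where $g>0$. The integrals of $e^\psi$ over $t<0$ and $t>0$ equal $\sqrt{4n}\,V/P$ and $\sqrt{4n}\,(1-V)/P$.

Allow $k$ and $n$ to be real. For small $(h,y,\mu)$, \eqref{eq:k} shows that $p$ and $p'$ are large, so $(\psi-C\log g)''\le-\frac14$ for any fixed $C$. The derivatives of $\psi$ in $(h,y,\mu)$ are bounded by polynomials in $|t|$ and $1/g$. By dominated convergence the two integrals are $C^5$ functions of $(h,y,\mu)$ near $0$, up to $\mu=0$.

Give $h,y$ weight one and $\mu$ weight two, and let $O_j$ denote terms of weight at least $j$. Then
\[
\psi=-\frac{t^2}2+ht+\frac{yt^3}6-\frac{hyt^2}2-\frac{(3y^2+2\mu)t^4}{24}+O_3 .
\]
Integrate, and use the symmetry $(t,h,y)\mapsto-(t,h,y)$. We obtain $z=h+y/3+O_3$ and
\[
\frac{P_*}P=1+\frac{h^2}2-\frac{y^2}6-\frac\mu4+O_4
=1+\frac{z^2}2-\frac{zy}3-\frac{y^2}9-\frac\mu4+O_4 .
\]
Take $(y,z)$ as coordinates. Near the origin $P_*/P$ is strictly concave in $y$. Its maximum point $y_*(z)=-\frac32z+O(\delta_0^3)$ is odd in $z$, with derivative close to $-\frac32$. By \eqref{eq:k},
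\[
\partial_yk=\frac{1+O_2}{2(y^2+\mu)^{3/2}},\qquad\partial_zk<0 .
\]
Set $k_*(z)=k(y_*(z),z)$. For $z>0$, \eqref{eq:k} gives $k_*\le1/(4y_*^2)\le z^{-2}$. By concavity the best integer $k$ satisfies $|k-k_*|<1$, and so $y=y_*+O(\delta_0^3)$. This gives the estimates for $h$ and $P$. Finally, at fixed volume $H=dP/dV$ decreases with $k$. So the perimeter of $T_k$ minus that of $T_{k+1}$ increases with $V$.
\end{proof}

\section{An inequality of Heintze--Karcher type}\label{sec:HK}

For $t\ge0$ and $j\ge0$ define
\[
\rho_j(t)=\frac1{j!}\int_0^\infty s^je^{-ts-s^2/2}\,ds,\qquad\rho_{-1}=1 .
\]
Then $\rho_j\sim t^{-j-1}$ at infinity, $(\rho_0,\rho_1,\rho_2,\rho_3)(0)=(\rho_*,1,\rho_*/2,1/3)$, and
\begin{equation}\label{eq:rec}
\rho_j'=-(j+1)\rho_{j+1},\qquad\rho_{j-1}=t\rho_j+(j+1)\rho_{j+1}.
\end{equation}
The ratio $(j+1)\rho_{j+1}/\rho_j$ is strictly increasing in $j$ by Cauchy--Schwarz. Hence so is $\rho_{j-1}/\rho_j$, and
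\begin{equation}\label{eq:logc}
\rho_2^2>\rho_1\rho_3,\qquad\rho_1\rho_2>\rho_0\rho_3,\qquad\rho_1\rho_2-\rho_0\rho_3\sim2t^{-7}\quad(t\to\infty).
\end{equation}

Rescale $\CP^n$ so that a given length $\ell$ becomes $1$, keeping the total volume equal to one. The number $4n$ in \eqref{eq:kahler} becomes $4n\ell^2$. In this metric consider the equation
\begin{equation}\label{eq:pde}
\dv\bigl(\rho_0(t)\,\nu\bigr)=1,\qquad t=\frac1{|\nabla v|},\qquad\nu=-\frac{\nabla v}{|\nabla v|}.
\end{equation}
In the next proposition $H,\alpha,\beta,\xi$ and the gradient $\nabla t$ refer to the level sets of $v$. Fix $\lambda\le4n\ell^2$ and set
\[
a=\rho_1,\qquad c=\rho_1-2\rho_3=\rho_3+t\rho_2,\qquad d=-t\rho_1+(\lambda-1)\rho_2,
\]
\[
\mathcal V=(aH+c\alpha+d)\,\nu+t^{-1}\bigl(a\nabla t+at\beta+c\,(\xi t)\,\xi\bigr).
\]

\begin{proposition}\label{prop:div}
If $v$ solves \eqref{eq:pde}, then wherever $\nabla v\neq0$,
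\[
\dv\mathcal V\le C(\lambda-1)^2-C^{-1}\mathcal S,\qquad
\mathcal S:=\rho_0^4\bigl((H-t)^2+\alpha^2+|\beta|^2+(\xi t)^2\bigr).
\]
\end{proposition}

\begin{proof}
The level sets move with normal speed $t$. Let a dot denote $t\partial_\nu$. The standard evolution equations for $\nu$ and $A$ give $\dot\xi=-J\nabla t$, $\dot H=-\Delta t-qt$, and
\[
\begin{aligned}
\dot\alpha&=-\nabla^2t(\xi,\xi)-t(|A\xi|^2+4\ell^2)+2\langle A\xi,\dot\xi\rangle\\
&=-\xi\xi t-3\langle\beta,\nabla t\rangle-t(\alpha^2+|\beta|^2+4\ell^2).
\end{aligned}
\]
Put $E=H-t$. Equation \eqref{eq:pde} reads $\dot t/t=-1+\rho_0E/\rho_1$. If $T$ is tangent to the level sets, its ambient divergence is $t^{-1}$ times the tangential divergence of $tT$. Using \eqref{eq:kahler}, the terms $\Delta t$, $\xi\xi t$ and $\dv\beta$ cancel, and we find $\dv\mathcal V\le\mathcal G+\mathcal P$ with
\begin{align*}
\mathcal G&=t^{-1}\Bigl(a'|\nabla t|^2+\bigl((at)'-3c\bigr)\langle\beta,\nabla t\rangle+c'(\xi t)^2\Bigr)-(a+c)|\beta|^2,\\
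\mathcal P&=a(H^2-\lambda-\alpha H)+c(\alpha H-\alpha^2)+dH+\frac{\dot t}t\,(a'H+c'\alpha+d').
\end{align*}
By \eqref{eq:rec}, $a'=-2\rho_2$, $c'=-2t\rho_3$ and $3c-a=2t\rho_2$. Therefore
\begin{align*}
\mathcal G&=-\frac{2\rho_2}t|\nabla t+t\beta|^2-4\rho_3|\beta|^2-2\rho_3(\xi t)^2,\\
\mathcal P&=-\Bigl(bE^2+\frac{2\rho_3}{\rho_1}E\alpha+c\alpha^2\Bigr)+(\lambda-1)\Bigl(\rho_2-\frac{3\rho_0\rho_3}{\rho_1}\Bigr)E,
\end{align*}
where $b=2\rho_0\rho_2/\rho_1-\rho_1$. Again by \eqref{eq:rec},
\[
b-c=\frac{4(\rho_2^2-\rho_1\rho_3)}{\rho_1},\qquad c-\frac{\rho_3}{\rho_1}=\frac{t(\rho_1\rho_2-\rho_0\rho_3)}{\rho_1}.
\]
By \eqref{eq:logc}, the quadratic form in $(E,\alpha)$ is positive definite for all $t\ge0$, and for large $t$ it is at least $t^{-4}(E^2+\alpha^2)$. So it is at least $C^{-1}\rho_0^4(E^2+\alpha^2)$. The last term of $\mathcal P$ is $O(|\lambda-1|\rho_0^3|E|)$, and Young's inequality finishes the proof.
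\end{proof}

\begin{proposition}\label{prop:apriori}
If $\delta_0$ is sufficiently small, every isoperimetric region satisfies
\[
h+\frac y3=z+O(\delta_0^2),\qquad|h|+|y|\lesssim\delta_0,\qquad\|Z\|_{\op}\lesssim\frac{\delta_0^{1/8}}{\sqrt n}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: one side.} Take $\ell=V/(\rho_*P)$, so that $V=\rho_*P$ in the rescaled metric. Let $U_j\subset\Omega$ and $v_j$ be given by Lemma \ref{lem:app}. Near the critical set $|\mathcal V|\le C_j|\nabla v_j|$. A cutoff in $|\nabla v_j|$ therefore shows that the divergence theorem applies on $U_j$.

The flux of $\mathcal V$ through $\partial U_j$ is the integral of $aH+c\alpha+d$. By \eqref{eq:pde}, $\int_{\partial U_j}\rho_0=|U_j|\to\rho_*P$. Since $\rho_0<\rho_*$ and $|\partial U_j|\to P$, we have $t\to0$ in measure on $\partial U_j$. The weights are bounded and $a,c\ge0$. So by Lemma \ref{lem:app} the part of $\partial U_j$ outside $\Sigma$ contributes at least $-o(1)$. On $\Sigma$ we use dominated convergence.

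Put $\kappa=h+y/3$ and $\lambda_+=4n\ell^2=(2VP_*/P)^2$. Proposition \ref{prop:div} gives, for every $\lambda\le\lambda_+$,
\begin{equation}\label{eq:HK}
\sqrt{\lambda_+}\,\kappa+\frac{\rho_*}2(\lambda-1)+\frac1{CV}\limsup_j\int_{U_j}\mathcal S\le C(\lambda-1)^2 .
\end{equation}
The complement of $\Omega$ satisfies the same inequality with $-\kappa$ and $\lambda_-=(2(1-V)P_*/P)^2$.

\smallskip
\emph{Step 2: both sides.} Suppose $V=\frac12$ and $P<P_*$. Adding the two inequalities with $\lambda$ slightly larger than $1$ gives a contradiction. Together with Lemma \ref{lem:tubes}, this shows that
\[
P_*\le I(\tfrac12)\le P_*(1+C/n).
\]
For general $V$, concavity shows that $p=P_*/P-1$ satisfies $-C/n\le p\lesssim\delta_0$. We have $\sqrt{\lambda_\pm}=(1+p)(1\mp z/\rho_*)$. Taking $\lambda=\lambda_\pm$ in \eqref{eq:HK}, we get
\[
\pm(\kappa-z)+\rho_*p+C^{-1}\limsup_j\int\mathcal S\lesssim\delta_0^2 .
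\]
Hence $|\kappa-z|$, $|p|$ and the two integrals of $\mathcal S$ are $O(\delta_0^2)$. In particular $I=P_*(1+O(\delta_0^2))$ on $[V-\delta_0,V+\delta_0]$. Now \eqref{eq:concave} gives $|h|\lesssim\delta_0$, and then $|y|\lesssim\delta_0$.

\smallskip
\emph{Step 3: the matrix $Z$.} Fix a unit vector $e\in\C^{n+1}$. On $U_j$, with $j$ large, put $s=e^*x$ and $u=e^*\nu$, where $\nu$ is the lifted normal of the level sets. Let $\tau=\delta_0^{1/4}$.

Take a cutoff $\omega(t)$ equal to $1$ on $[\tau,1/\tau]$ and supported in $[\tau/2,2/\tau]$. The ambient divergence of $\omega\xi$ is $(\omega'+\omega/t)\,\xi t$. Multiply the last identity in \eqref{eq:D} by $\omega$ and integrate. Since $\int_{\CP^n}|s|^2=1/(n+1)$ and $\ell^{-1}\lesssim\sqrt n$, we obtain
\[
\int\omega|u|^2\lesssim\frac1n+\frac1{\ell\tau}\int_{\operatorname{supp}\omega}\bigl(|\alpha|+|\beta|+|\xi t|\bigr)|s|\lesssim\tau^{-3}\delta_0=\tau .
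\]
The field $(\rho_0(t)-\rho_0(\tau))_+\nu$ has flux $O(\tau)$. On $\{t<\tau\}$ its divergence is $1-\rho_0(\tau)(t+E)$. Thus $|\{t<\tau\}|\lesssim\tau+\delta_0$. On $\{t>1/\tau\}$ we have $\rho_0\le\tau$. Altogether, $\int_{U_j}\rho_0^2|u|^2\lesssim\tau$.

Let $f=|s|^2-\frac1{n+1}$. Multiply \eqref{eq:pde} by $f$, use $|\partial_\nu f|\le2\ell|s||u|$, and let $j\to\infty$. This gives
\[
\frac1V\int_\Omega f=[f]+O(\sqrt\tau/n).
\]
The same holds for the complement. Subtracting, and using $\int_{\CP^n}f=0$, we get $\int_\Omega f=O(\sqrt\tau/n)$. In the original metric $\Delta f=-4(n+1)f$ on $\CP^n$, so
\[
P\,e^*Ze=\frac12\int_\Sigma\partial_\nu f=-2(n+1)\int_\Omega f=O(\sqrt\tau).\qedhere
\]
\end{proof}

\section{A rigidity theorem for stable hypersurfaces}\label{sec:stable}

In this section we use only the stability of $\Sigma$. Put
\[
\Lambda=\sqrt{1+H^2},\qquad\delta=\Lambda/\sqrt n,\qquad\epsilon=\delta^{1/8},\qquad\Gamma=1-\tfrac12\ab H-\tfrac14H^2 .
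\]

\begin{theorem}\label{thm:stable}
For every $C_0$ there is $\delta_1>0$ such that $\Omega$ is a tube whenever
\[
\delta\le\delta_1,\qquad|\ab|\le C_0\Lambda,\qquad\|Z\|_{\op}\le C_0\epsilon/\sqrt n,\qquad\Gamma\ge\Lambda^2/C_0 .
\]
\end{theorem}

We assume these hypotheses throughout the section, and constants may depend on $C_0$. For a unit vector $e$ we write $s=e^*x$ and $u=e^*\nu$. We begin with the index form of our test functions.

\begin{proposition}\label{prop:identity}
Let $\eta$ be a real Lipschitz function and $R$ a constant matrix. Set
\begin{gather*}
\Phi=(1+\eta)\nu\nu^*-(1-\eta)xx^*-\tfrac\ab2W,\\
w=\zeta+\eta(2x+\alpha\nu+\beta)+(D\eta)\nu .
\end{gather*}
Then
\begin{equation}\label{eq:QW}
Q(x\nu^*R)=H\tr R^*ZR-2\|R^*\nu\|^2 .
\end{equation}
If $ZR=[\Phi]$, then $\Phi-x\nu^*R$ has mean zero and
\begin{equation}\label{eq:QF}
\begin{aligned}
Q(\Phi-x\nu^*R)={}&2\|\nabla\eta\|^2+4[\eta(G-\ab H)]+2\|\xi\eta\|^2\\
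&-2\|w-R^*\nu\|^2-H\tr R^*ZR .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
The matrices $E_1=xx^*$, $E_2=\nu\nu^*$, $E_3=W$ are pointwise orthogonal, and $\langle E_i,dE_j\rangle=0$ for all $i,j$. By Lemma \ref{lem:basic},
\[
\bigl(\langle E_i,LE_j\rangle\bigr)=
\begin{pmatrix}
G+2&2&-2H\\
2&2|D\nu|^2-G&4\alpha-2H\\
-2H&4\alpha-2H&8
\end{pmatrix}.
\]
Put $w_0=w-(D\eta)\nu=2\eta x+((1+\eta)\alpha-\ab)\nu+(1+\eta)\beta$. Then
\begin{equation}\label{eq:QPhi}
Q(\Phi)=\bigl[2|\nabla\eta|^2+4\eta(G-\ab H)-2|w_0|^2\bigr].
\end{equation}
Since $D\eta$ is purely imaginary, $|w|^2=|w_0|^2+(\xi\eta)^2$.

By \eqref{eq:Lxn},
\[
x^*L(x\nu^*)=-Hx^*+2\nu^*,\qquad\nu^*L(x\nu^*)=-H\nu^*+2(D\nu)^* .
\]
The first formula gives \eqref{eq:QW}. Together they give
\[
\begin{aligned}
Q(\Phi,x\nu^*R)=H\re\tr([\Phi]R)-2\re\bigl[&\nu^*R\bigl((\eta-1)x-\tfrac\ab2\nu\bigr)\\
&+(D\nu)^*R\bigl((1+\eta)\nu-\tfrac\ab2x\bigr)\bigr].
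\end{aligned}
\]
Integrating $D$ by parts turns the mean on the right into $[\nu^*Rw]$. Combining the three formulas proves \eqref{eq:QF}.
\end{proof}

\begin{lemma}\label{lem:bounds}
For every unit vector $e$ we have $[e^{m|s|^2/8}]\le C$. Moreover,
\begin{gather}
X\le\frac{2+C\epsilon}m,\qquad[\mathcal E]+|[G]|\lesssim\Lambda^2,\label{eq:b1}\\
(2-2\epsilon)Y\le\Bigl(1-\frac4{m+1}\Bigr)HZ+(2+C\epsilon)mZ^2,\label{eq:b2}\\
\|Y\|_{\op}\lesssim\epsilon^2,\qquad\|D\nu\|\lesssim\epsilon\sqrt m .\label{eq:b3}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:Dxx},
\[
\Delta|s|^2\le4-\bigl(2(m+1)-H^2/2\bigr)|s|^2\le4-m|s|^2 .
\]
Averaging the first inequality bounds $X$. Since $|\nabla|s|^2|^2\le4|s|^2$, the identity $[\Delta e^{m|s|^2/8}]=0$ gives $[(8-m|s|^2)e^{m|s|^2/8}]\ge0$. The exponential bound follows.

Apply \eqref{eq:stab} to $xx^*$. We get $[G]+2\le2(2m+[G])\|X\|_{\op}$, so $[G]\le C$. Since $[G]=\ab H+[\mathcal E]$ by \eqref{eq:kahler}, this proves \eqref{eq:b1}.

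Next apply \eqref{eq:stab} to $x\nu^*e$, for all $e$. By \eqref{eq:QW} and \eqref{eq:moments},
\[
2Y\le HZ+(4m-[q])Z^2+H\bigl(Z(Y-X)+(Y-X)Z\bigr).
\]
Substitute $X=(2-HZ-Y)/(m+1)$ and use $H(ZY+YZ)\le\epsilon Y+\epsilon^{-1}H^2Z^2$. This gives \eqref{eq:b2}, and the hypothesis on $Z$ then bounds $Y$. Finally, \eqref{eq:stab} for $\nu\nu^*$ gives $2\|D\nu\|^2\le[G]+2[q]\|Y\|_{\op}$.
\end{proof}

The next proposition is where the hypothesis on $\Gamma$ enters.

\begin{proposition}\label{prop:direction}
The matrix $Z$ is invertible, and there is no unit vector $e$ with
\begin{equation}\label{eq:bad}
m\bigl\|u+\tfrac H2s\bigr\|^2+\|\alpha-\ab\|^2\le\epsilon^{1/7}\Lambda^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $f=|s|^2-[|s|^2]$. By \eqref{eq:Dxx},
\begin{equation}\label{eq:gradf}
\|\nabla f\|^2=2(m+1)[f^2]+2\bigl[f(|u|^2+H\re s\bar u)\bigr].
\end{equation}
We have $Df=-2i\im s\bar u$. The identity $[D(fs\bar u)]=0$ and \eqref{eq:D} give
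\[
[\langle\beta,\nabla f^2\rangle]=4\bigl[f(|u|^2-|s|^2-\alpha\re s\bar u)\bigr]+8\bigl[(\im s\bar u)^2\bigr].
\]
Insert \eqref{eq:kahler} into $Q(f)\ge0$ and discard $\mathcal Ef^2$. The terms $2m[f^2]$ cancel, and
\begin{equation}\label{eq:I}
0\le\bigl[-(2+\alpha H)f^2+6f|u|^2+(2H-4\alpha)f\re s\bar u+8(\im s\bar u)^2\bigr].
\end{equation}
We also note that
\begin{equation}\label{eq:gradf2}
|\nabla f|^2=4\bigl(|s|^2-|s|^4-(\re s\bar u)^2\bigr).
\end{equation}

Suppose that $Ze=0$. Then $u\equiv0$ by \eqref{eq:b2}, and the equation for $\Delta\nu$ gives $H=0$. Now \eqref{eq:I} forces $f\equiv0$, and \eqref{eq:gradf2} forces $|s|\equiv0$ or $|s|\equiv1$. This is impossible on a hypersurface.

Suppose next that \eqref{eq:bad} holds. Put $\tilde u=u+\frac H2s$ and $\chi=1+m|s|^2$. Then $|f|+|s|^2\lesssim\chi/m$ and $|\tilde u|^2\lesssim\chi$. Split $\Sigma$ according to whether $\chi\le C\log(1/\delta)$, and use the exponential bound of Lemma \ref{lem:bounds} on the rest. We get
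\[
[\chi^3|\tilde u|^2]\lesssim\epsilon^{1/7}\log^3(1/\delta)\,\frac{\Lambda^2}m+\delta^3=o\Bigl(\frac{\Lambda^2}m\Bigr),
\]
where $o(\cdot)$ refers to $\delta\to0$.

Substitute $u=-\frac H2s+\tilde u$ in \eqref{eq:I}. Since $[f|s|^2]=[f^2]$, the right side equals $-2\Gamma[f^2]$ plus a remainder bounded by a constant times
\[
\Bigl[\frac{\Lambda|\alpha-\ab|\chi^2}{m^2}+\frac{(\Lambda+|\alpha|)\chi^{3/2}|\tilde u|}{m^{3/2}}+\frac{\chi|\tilde u|^2}m\Bigr]=o\Bigl(\frac{\Lambda^2}{m^2}\Bigr).
\]
On the other hand, $[|s|^2]\ge1/m$ by \eqref{eq:moments} and \eqref{eq:b3}. So \eqref{eq:gradf2} gives $\|\nabla f\|^2\gtrsim1/m$, and \eqref{eq:gradf} gives $[f^2]\gtrsim m^{-2}$. As $\Gamma\gtrsim\Lambda^2$, this contradicts \eqref{eq:I}.
\end{proof}

\begin{proposition}\label{prop:key}
We have $\zeta\equiv0$. That is, $\beta\equiv0$ and $\alpha$ is constant.
\end{proposition}

\begin{proof}
Suppose that $\Theta:=\|\zeta\|^2=\|\alpha-\ab\|^2+\|\beta\|^2$ is positive. By \eqref{eq:B} and Cauchy--Schwarz, $|B|^2\le\|X\|_{\op}\Theta\lesssim\Theta/m$. Put
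\[
b=\frac m2|B|^2,\quad M=\frac m4B,\quad f=x^*Mx,\quad g=\nu^*M\nu,\quad\sigma=\re\nu^*Mx .
\]
Then $b\lesssim\Theta$, and Lemma \ref{lem:bounds} gives
\begin{equation}\label{eq:M}
\begin{gathered}
\|\nabla f\|^2\le4\|Mx\|^2\le(1+C\epsilon)b,\qquad\|f-[f]\|^2\lesssim\Theta/m,\\
\|M\nu\|\lesssim\epsilon\sqrt{m\Theta},\qquad[|\nabla f|^4]\lesssim\Theta^2 .
\end{gathered}
\end{equation}
For the last bound, write $|Mx|^2=\sum\lambda_j^2|s_j|^2$ in an eigenbasis of $M$ and use $[|s_j|^4]\lesssim m^{-2}$.

\smallskip
\emph{Step 1: $\sigma$ is almost constant.} We have
\[
\tr M\mathcal A=\dv(M\nu)^\top+m\sigma+Hg,
\]
\[
\nabla\sigma=(M\nu)^\top+\tfrac12\hat A\nabla f,\qquad\nabla g=2\hat A(M\nu)^\top .
\]
So \eqref{eq:Lxn} and two integrations by parts give
\[
Q(\sigma)=\bigl[2|(M\nu)^\top|^2-\tfrac12g\Delta f+H\sigma(f-g)-2m\sigma^2\bigr].
\]
By \eqref{eq:Dxx}, $-\frac12\Delta f$ is $(m+1)f+g+H\sigma$ minus its mean. Hence $\|\Delta f\|\lesssim\sqrt{m\Theta}$, and $Q(\sigma)\le-2m[\sigma^2]+C\epsilon m\Theta$. By \eqref{eq:moments}, $[q\sigma]=2m[\sigma]+H[g-f]$. Now \eqref{eq:stab} gives $\|\sigma-[\sigma]\|^2\lesssim\epsilon\Theta$. Pairing \eqref{eq:B} with $2M$, we deduce
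\begin{equation}\label{eq:betaf}
[\langle\beta,\nabla f\rangle]=b-2[(\alpha-\ab)\sigma]=b+O(\epsilon^{1/2}\Theta).
\end{equation}
With \eqref{eq:M} and Young's inequality, this implies
\begin{equation}\label{eq:bessel}
b\le\|\beta\|^2+C\epsilon^{1/2}\Theta .
\end{equation}

\smallskip
\emph{Step 2: the choice of $\eta$.} Let $\theta=\epsilon^{-2/3}\sqrt{\Theta/m}$. Truncate $f-[f]$ at the levels $\pm\theta$ and subtract $\theta$. Call the result $\eta$, so that $-2\theta\le\eta\le0$. By \eqref{eq:M} and the inequalities of Cauchy--Schwarz and Chebyshev,
\[
\|\nabla\eta-\nabla f\|^2\lesssim\Theta\,\frac{\|f-[f]\|}\theta\lesssim\epsilon^{2/3}\Theta .
\]
Since $\eta\mathcal E\le0$, \eqref{eq:kahler} and \eqref{eq:betaf} give
\begin{equation}\label{eq:gain}
\begin{aligned}
2\|\nabla\eta\|^2+4[\eta(G-\ab H)]
&\le2\|\nabla f\|^2-4[\langle\beta,\nabla\eta\rangle]+8|H|\theta\sqrt\Theta\\
&\le-2b+C\epsilon^{1/3}\Theta .
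\end{aligned}
\end{equation}
Next, $\xi\xi f=2g-2\re(D\nu)^*Mx$. Therefore, by \eqref{eq:b3} and \eqref{eq:M},
\[
\|\xi\eta\|^2=[\xi\eta\,\xi f]=-[\eta\,\xi\xi f]\lesssim\theta\epsilon\sqrt{m\Theta}=\epsilon^{1/3}\Theta .
\]
It follows that $\|w-\zeta\|^2\lesssim\epsilon^{1/3}\Theta$. Also $[\Phi]-B=[\eta(xx^*+\nu\nu^*)]$ has norm $O(\theta\epsilon)$ by \eqref{eq:b1} and \eqref{eq:b3}. Hence
\begin{equation}\label{eq:meanPhi}
m|[\Phi]|^2=2b+O(\epsilon^{1/3}\Theta).
\end{equation}

\smallskip
\emph{Step 3: stability.} Let $R=Z^{-1}[\Phi]$. If $e_j$ is an orthonormal eigenbasis of $Z$ with eigenvalues $c_j$, then
\[
K:=-H\tr R^*ZR=\sum_j\frac{-H}{c_j}\,|e_j^*[\Phi]|^2 .
\]
Stability, \eqref{eq:QF} and \eqref{eq:gain} give
\begin{equation}\label{eq:main}
2\|w-R^*\nu\|^2\le K-2b+C\epsilon^{1/3}\Theta .
\end{equation}
For $e=e_j$ put $\gamma_j=\|u\|^2-c_j^2/\|s\|^2$, which is nonnegative by Cauchy--Schwarz. By \eqref{eq:b1} and \eqref{eq:b2},
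\begin{equation}\label{eq:eig}
\gamma_j-\Bigl(1-\frac4{m+1}\Bigr)Hc_j\le(1+C\epsilon)mc_j^2 .
\end{equation}
Thus $-H/c_j\le(1+C\epsilon)m$ for all $j$. Together with \eqref{eq:meanPhi} and \eqref{eq:main}, this shows that
\[
K=2b+O(\epsilon^{1/3}\Theta),\qquad\|\zeta-R^*\nu\|^2\lesssim\epsilon^{1/3}\Theta .
\]
Multiply \eqref{eq:b2} by $R^*$ on the left and $R$ on the right, and take the trace:
\[
(2-2\epsilon)\|R^*\nu\|^2\le-\Bigl(1-\frac4{m+1}\Bigr)K+(2+C\epsilon)m|[\Phi]|^2\le2b+C\epsilon^{1/3}\Theta .
\]
Consequently $\Theta\le b+C\epsilon^{1/6}\Theta$. By \eqref{eq:bessel} and \eqref{eq:b1}, we conclude that
\[
\Theta\lesssim b,\qquad\Theta\lesssim\|\beta\|^2\lesssim\Lambda^2,\qquad\|\alpha-\ab\|^2\lesssim\epsilon^{1/6}\Lambda^2 .
\]

Since $\Theta\lesssim b$, we have $K\ge(1-C\epsilon^{1/3})m|[\Phi]|^2>0$. So for some $j$,
\[
c_j=-\frac Hm\bigl(1+O(\epsilon^{1/3})\bigr).
\]
Take $e=e_j$. Then \eqref{eq:eig} gives $\gamma_j\lesssim\epsilon^{1/3}\Lambda^2/m$, and \eqref{eq:moments} gives $\|s\|^2=(2+O(\epsilon))/m$. Therefore
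\[
\bigl\|u+\tfrac H2s\bigr\|^2=\gamma_j+\frac{\bigl(c_j+\frac H2\|s\|^2\bigr)^2}{\|s\|^2}\lesssim\epsilon^{1/3}\frac{\Lambda^2}m .
\]
For small $\delta_1$, this contradicts Proposition \ref{prop:direction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Take $\eta=0$. By Proposition \ref{prop:key}, \eqref{eq:B} and \eqref{eq:QPhi}, we have $[\Phi]=0$ and $Q(\Phi)=0$. Stability then shows that $L\Phi$ is a constant matrix. Lemma \ref{lem:basic} gives
\[
(L\Phi)x=-(G-\ab H)x=-\mathcal Ex .
\]
A real hypersurface is not contained in finitely many proper linear subspaces, so $L\Phi$ is a multiple of the identity. It is traceless because $\Phi$ is. Hence $\mathcal E=0$, which means that $A$ commutes with the tangential part of $J$.

By Okumura's theorem \cite{Okumura}, a real hypersurface of $\CP^n$ with this property is locally an open part of some $\partial T_k(r)$. Since $\Sigma$ is connected, it lies in a single one. By the constancy theorem, $\Omega$ is one of its two sides.
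\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By passing to complements we may assume $z\ge0$. We take $\varepsilon$ small and $n_0$ large, so that $\delta_0$ is small. Let $\Omega$ be an isoperimetric region. Proposition \ref{prop:apriori} gives $y=3(z-h)+O(\delta_0^2)$, and hence
\begin{equation}\label{eq:Gamma}
\frac\Gamma{4n}=\frac1{4n}-\frac{hy}2-\frac{h^2}4=\frac1{4n}+\frac54h^2-\frac32hz+O(\delta_0^3).
\end{equation}
We claim that $\Omega$ is a tube if
\begin{equation}\label{eq:alt}
z\le\frac1{2\sqrt n}\qquad\text{or}\qquad h\ge1.3\,z .
\end{equation}
In the first case $\frac54h^2-\frac32hz\ge-\frac9{20}z^2\ge-\frac9{80n}$. In the second case $\frac54h^2-\frac32hz\ge\frac1{11}h^2$. In both cases $\delta$ is comparable to $\delta_0$, and \eqref{eq:Gamma} gives $\Gamma\gtrsim\Lambda^2$. By Proposition \ref{prop:apriori}, the hypotheses of Theorem \ref{thm:stable} hold with an absolute constant $C_0$. This proves the claim.

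Now let $z>1/(2\sqrt n)$, and suppose that the isoperimetric regions with parameter $z'=0.9z$ are tubes. By Proposition \ref{prop:apriori} and Lemma \ref{lem:tubes}, their normalized mean curvature is
\[
h'=1.35\,z+O(\delta_0^3)\ge1.3\,z,
\]
because $\delta_0\le3z$. They have larger volume than $\Omega$, so \eqref{eq:concave} gives $h\ge h'$. Thus \eqref{eq:alt} holds and $\Omega$ is a tube. By induction on the least $j$ with $0.9^jz\le1/(2\sqrt n)$, every isoperimetric region with $|V-\frac12|\le\varepsilon$ is a tube.

These tubes have $|h|+|y|\le\varepsilon_1$, so Lemma \ref{lem:tubes} describes them. In particular $k$ is nondecreasing in $V$. As $V$ runs through the interval, $k_*$ takes every value in $[k_0,n-1-k_0]$, where $k_0=\varepsilon^{-2}$. When $k_*$ equals an integer $k$, the tubes around $\CP^k$ are the only minimizers. By continuity this persists for nearby volumes.
\end{proof}

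\begin{proof}[Proof of Corollary \ref{cor:gauss}]
We may assume $V<\frac12$. By mollification and the coarea formula, it suffices to bound from below the perimeter of a bounded smooth $S^1$-invariant set $F\subset\C^d$. The map
\[
S^{2n+1}\to\C^d,\qquad x\mapsto\sqrt{2n+2}\,(x_1,\dots,x_d)
\]
is $\sqrt{2n+2}$-Lipschitz. The density of the image measure converges locally uniformly to the standard Gaussian density. So the preimages of $F$ define regions of $\CP^n$ with volumes tending to $\gamma(F)$ and with
\[
\limsup_n\frac P{\sqrt{2n+2}}\le P_\gamma(F).
\]
By Theorem \ref{thm:main} and Lemma \ref{lem:tubes}, for large $n$ each of them has at least the perimeter of a tube $T_k$ of equal volume with $k+1\le(V-\frac12)^{-2}\le d$. Along a subsequence $k$ is constant. These tubes are preimages of complements of cylinders $B^{2k+2}_R\times\C^{d-k-1}$. Their volumes and rescaled perimeters converge to those of such a complement of measure $\gamma(F)$.
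\end{proof}

\appendix
\section{The auxiliary Dirichlet problem}\label{app}

We work in the rescaled metric of Proposition \ref{prop:apriori}, in which $V=\rho_*P$. Constants in this appendix may depend on $n$ and on the domain. The boundary estimate below is of the type used for functionals of linear growth in \cite{BBM}.

\begin{lemma}\label{lem:app}
There are smooth domains $U_j\subset\Omega$ with $|U_j|\to V$ and $|\Sigma\setminus\partial U_j|\to0$ such that
\[
\int_{\partial U_j\setminus\Sigma}(1+|A^-|)\to0,
\]
where $A^-$ is the negative part of the shape operator. On each $U_j$, equation \eqref{eq:pde} has a positive solution $v_j\in C^\infty(\overline{U_j})$ with $v_j=0$ and $\nabla v_j\ne0$ on $\partial U_j$.
\end{lemma}

\begin{proof}
Cover the singular set, together with one point of $\Sigma$, by finitely many balls with $\sum r_i^{2n-2}<1/j$. Choose the radii so that the spheres and $\Sigma$ meet transversally, and remove the balls from $\Omega$. The result is an intersection of smooth domains. Round its corners by a regularized maximum of the defining functions. The Hessian of a regularized maximum is a convex combination of the Hessians plus a nonnegative form. So $A^-$ stays bounded on the rounded part, whose area can be made arbitrarily small. The spheres contribute at most $C\sum r_i^{2n-2}$. This gives $U=U_j$.

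Since $|U|<V$ and $I$ is strictly concave, there is $\bar\rho<\rho_*$ such that $|F|\le\bar\rho P(F)$ for all $F\subset U$. Equation \eqref{eq:pde} can be written as
\[
-\dv\Bigl(\nabla v\int_0^\infty e^{-s-s^2|\nabla v|^2/2}\,ds\Bigr)=1 .
\]
It is elliptic with smooth coefficients. By the Leray--Schauder theory \cite{GT}, it suffices to bound $v$ in $C^1$ when the right side is any constant in $[0,1]$. The maximum principle gives $v\ge0$.

Fix $\hat\rho\in(\bar\rho,\rho_*)$. Then $|\nabla v|\rho_0(t)\ge\hat\rho|\nabla v|-C$. Testing the equation with $(v-l)_+$ for $l\ge0$, and using the coarea formula, we get
\[
\hat\rho\int_{\{v>l\}}|\nabla v|-C|\{v>l\}|\le\int(v-l)_+\le\bar\rho\int_{\{v>l\}}|\nabla v| .
\]
By the Sobolev inequality, $\int(v-l)_+\le C|\{v>l\}|^{1+1/(2n)}$. This bounds $\sup v$.

Let $r$ be the distance to $\partial U$, and consider $\psi=N^{-1}\log(1+Nr/t_0)$ on $\{r<1/(2N)\}$, with $t_0\le\frac12$. For this function $t=t_0+Nr\le1$, and the left side of \eqref{eq:pde} equals $N\rho_1(t)-\rho_0(t)\Delta r$. This is at least $1$ if $N$ is large. For small $t_0$ we have $\psi\ge\sup v$ on $\{r=1/(2N)\}$. Hence $v\le\psi$, and $|\nabla v|\le1/t_0$ on $\partial U$.

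The right side is constant and the Ricci curvature is positive. By the Bochner formula, $|\nabla v|^2$ is therefore a subsolution of the linearized equation, and it attains its maximum on $\partial U$. This gives the $C^1$ bound. Positivity of $v$ and $\nabla v\neq0$ on $\partial U$ follow from the strong maximum principle and Hopf's lemma.
\end{proof}

\end{document}
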